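\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\FK}{\mathbb{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\fil}{\operatorname{fill}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[The natural boundary of the Ising pressure]{Gaussian deconvolution and the natural boundary\\ of the pressure of the Ising model}
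\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Langer's theory of metastability assumes that the pressure of the Ising model can be continued analytically in the magnetic field, around the singularity at $h=0$ and across the line of Lee--Yang zeros. We show that this assumption fails on $\Z^d$ for every $d\geq 2$. For all low temperatures outside a set of Hausdorff dimension zero, the whole imaginary axis is a natural boundary, and the density of the zeros is smooth but nowhere analytic. The same holds on a segment around $h=0$ for all temperatures below the critical one, again outside a set of dimension zero. We write the spacing of the zeros as the residue of a Gaussian deconvolution, and prove that it is holomorphic in the temperature. An analytic continuation would then propagate to zero temperature, where cubic droplets forbid it.
\end{abstract}

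\maketitle

\section{Introduction}

Let $d\geq 2$, and let $f(\beta,h)$ be the pressure of the nearest-neighbour Ising model on $\Z^d$:
$$f(\beta,h)=\lim_{\Lambda\uparrow\Z^d}\frac{1}{|\Lambda|}\log\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\Big(\beta\sum_{v\sim w}\sigma_v\sigma_w+h\sum_v\sigma_v\Big).$$
By the theorem of Lee and Yang \cite{LY52}, the zeros in $h$ of the partition functions are purely imaginary, and for $\Re h>0$,
\begin{equation}\label{eq:LY}
f(\beta,h)=d\beta+h+\int_{[0,\pi)}\log\big(1-\E^{-2(h-\I\theta)}\big)\,\nu_\beta(d\theta).
\end{equation}
Here $\nu_\beta$, the limiting distribution of the zeros, is a symmetric $\pi$-periodic measure on $\R$ with mass one per period. In the variable $z=\E^{-2h}$, the imaginary axis is the Lee--Yang circle.

\begin{definition}
An interval $\I I$ of the imaginary axis is a natural boundary at inverse temperature $\beta$ if there is no $\theta\in I$ such that $f(\beta,\cdot)$ extends holomorphically from $\{\Re h>0\}$ to a neighbourhood of $\I\theta$.
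\end{definition}

In the ordered phase of the Curie--Weiss model, the pressure can be continued through $h=0$, and the continuation describes the metastable state. For short-range models, Andreev, Fisher and Langer \cite{And64,Fis67,Lan67} predicted that droplets create an essential singularity at $h=0$. Isakov \cite{Isa84} proved this at low temperature. Langer proposed to go \emph{around} the singular point: one continues $f$ through the complex plane to small negative $h$, and the imaginary part that it acquires there governs the decay of the metastable state. Every such path crosses the imaginary axis, and Isakov's theorem leaves open whether the crossing is possible.
\bigskip

This paper has three aims:
\begin{itemize}
\item to show that Langer's continuation does not exist, for almost every temperature below the critical one;
\item to show that for almost every low temperature, the pressure cannot be continued out of the half-plane along any path;
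\item to determine the regularity of the distribution of the zeros in both situations.
\end{itemize}
We denote by $\beta_c$ the critical inverse temperature.

\begin{theorem}\label{thm:main}
Let $d\geq2$. There are $\beta_0<\infty$ and a set $\mathcal N\subset(\beta_c,\infty)$, which is a countable union of compact sets of zero logarithmic capacity, with the following properties.
\begin{enumerate}[(i)]
\item For $\beta\geq\beta_0$, the measure $\nu_\beta$ has a positive $\mathcal C^\infty$ density on $\R$. If moreover $\beta\notin\mathcal N$, this density is nowhere analytic and $\I\R$ is a natural boundary.
\item For every $\beta_1>\beta_c$ there is $\theta_0>0$ such that, for $\beta\geq\beta_1$, the measure $\nu_\beta$ has a positive $\mathcal C^\infty$ density on $I=(-\theta_0,\theta_0)$. If moreover $\beta\notin\mathcal N$, this density is nowhere analytic on $I$ and $\I I$ is a natural boundary.
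\end{enumerate}
\end{theorem}

The set $\mathcal N$ has Hausdorff dimension zero. In particular it contains no interval, so there is no exceptional temperature for continuation in both variables: $f$ has no holomorphic extension to a neighbourhood in $\CC^2$ of any of the points $(\beta,\I\theta)$ covered by (i) or (ii).

\begin{remark}
We expect $\mathcal N$ to be empty, but we do not prove it. For $\beta_c<\beta<\beta_0$, we prove nothing about the part of the axis far from the origin.
\end{remark}

\subsection{Analytic continuation and the droplet picture}
The closest earlier results are those of Isakov \cite{Isa84} and of Friedli and Pfister \cite{FP04}, who extended his theorem to two-phase models satisfying the Peierls condition. They concern the real transition point, at sufficiently low temperature. Their proofs use the fact that large droplets contribute with the same sign to the high derivatives of $f$, and this is no longer true when $h$ is imaginary. The low-temperature zeros were located with great precision by Biskup, Borgs, Chayes, Kleinwaks and Koteck\'y \cite{BBCKK04}, through metastable free energies which are differentiable but are not required to be analytic.

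On the physics side, the continuation to the negative axis was computed perturbatively for the square lattice by Rutkevich \cite{Rut01}. It is also part of the analyticity assumptions of Fonseca and Zamolodchikov \cite{FZ03} for the Ising field theory. Theorem \ref{thm:main} concerns the lattice model at a fixed temperature. It contradicts neither a continuation of the scaling limit, nor the use of Langer's formula as an asymptotic description. The possibility of a natural boundary in the field has been discussed in connection with the singularities of the planar susceptibility, see \cite{ONGP01,AJJMM17}. Two recent preprints address the related question of closed formulas: \cite{LT26}, where droplets are the obstruction, and \cite{LLQS26}. We know of no earlier proof of a natural boundary in $h$ at a fixed positive temperature.

\subsection{The method of residues}\label{subsec:method}
The transform \eqref{eq:residue} below is related to an identity of M\'eliot and Nikeghbali \cite[Proposition 5 and Theorem 6]{MN14}, which builds on a lemma of Ellis and Newman \cite{EN78}. The residue $\esper[\E^{\zeta X}]\,\E^{-\lambda\zeta^2/2}$, which is left when a Gaussian of variance $\lambda$ is removed from a variable $X$, is proportional to a probability density. One obtains this density by tilting the law of $X$ by $\E^{x^2/2\lambda}$, dividing by $\lambda$, and adding a Gaussian of variance $1/\lambda$.

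This identity can be read in the reverse direction. Given a density $g$, let $X_\lambda/\lambda$ have a density proportional to $\E^{-\lambda y^2/2}g(y)$. The residue of $X_\lambda$ is then proportional to the entire function
\begin{equation}\label{eq:residue}
\psi_\lambda(\zeta)=\sqrt{\frac{\lambda}{2\pi}}\int \E^{-\frac{\lambda(\zeta-y)^2}{2}}\,g(y)\,dy .
\end{equation}
On the real line, $\psi_\lambda$ converges to $g$ as $\lambda\to\infty$. It stays bounded on a complex disc only if $g$ is analytic. Analyticity thus becomes a bound on the size of the residues, and such a bound can be interpolated when $g$ depends holomorphically on a parameter.

Our parameter is $u=\E^{-2\beta}$. To obtain holomorphic dependence on $u$, we follow a zero of given rank instead of looking at a given angle. Let $N_\beta$ be the odd function with $N_\beta(\theta)=\pi\,\nu_\beta([0,\theta])$ for $\theta>0$. Where it is invertible, we call its inverse $\Theta(u,\cdot)$ the \emph{quantile function}. We shall apply \eqref{eq:residue} to $g=\partial_y\Theta(u,y)$, which is the macroscopic spacing of the zeros.

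In analysis, \eqref{eq:residue} is known as the Fourier--Bros--Iagolnitzer transform \cite{Sjo82}. The propagation of analyticity along a complex parameter is a classical phenomenon, which goes back to Hartogs; see \cite{Sic69,HT83}. We prove the version that we need.

\subsection{Notation and outline}
Distances in $\Z^d$ are $\ell^\infty$ distances, and two points at distance $1$ are adjacent. Connectedness of sets refers to this adjacency, unless we speak of nearest neighbours or of percolation clusters. Let $A$ be finite and connected. Its \emph{holes} are the finite components of $A^c$, and $\fil(A)$ is the union of $A$ and its holes. Every axis-parallel half-line starting in $\fil(A)$ meets $A$, so $|\fil(A)|\leq|A|^{d/(d-1)}\leq |A|^2$ by the Loomis--Whitney inequality. Let $\partial A$ be the set of points at distance $1$ from $A$. The \emph{shells} of $A$ are the intersections of $\partial A$ with the components of $A^c$. Each shell is connected \cite{Tim13}.

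In Section \ref{sec:contour}, we show that the quantiles are holomorphic in $u$ near $0$. Section \ref{sec:gauss} contains the argument on residues, and Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Part (ii) requires a contour representation at every $\beta>\beta_c$, which is constructed in the appendix (Section \ref{sec:coarse}).

\section{Quantiles of the Lee--Yang zeros: the contour method}\label{sec:contour}

\subsection{Contour models}
We use the setting of Pirogov--Sinai theory, see \cite[Chapter 7]{FV17}. A contour $Y$ is a finite non-empty connected set $\overline Y\subset\Z^d$, its support, together with a label $\pm1$ on each component of the complement. We write $|Y|=|\overline Y|$. The label of the infinite component is $s(Y)$, and $\Int Y$ is the union of the holes with label $-s(Y)$. Reversing all the labels gives the contour $-Y$.

A family of contours is \emph{compatible} if the supports are at mutual distances at least $2$. It is \emph{matching} if moreover some function $\eta$ on the complement of the supports takes equal values at adjacent points, and agrees on each shell with the label. We extend $\eta$ to $\overline Y$ by the value $s(Y)$. Given weights $\rho(Y)\in\CC$, a number $a\in\CC$, a sign $s$ and a finite set $W$ with connected complement, put
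\begin{equation}\label{eq:Z}
Z^s(W)=\sum\ \E^{a\sum_{x\in W}\eta(x)}\prod_Y\rho(Y).
\end{equation}
The sum runs over the matching families with supports at distance at least $2$ from $W^c$, and with $\eta=s$ on $W^c$.

For a function $K$ on contours, let $\Xi^s(W,K)$ be the sum of $\prod K(Y)$ over the compatible families of contours with $s(Y)=s$ and at distance at least $2$ from $W^c$. Summing over the external contours and iterating gives the usual identity
\begin{equation}\label{eq:polymer}
Z^s(W)=\E^{sa|W|}\,\Xi^s(W,K),\qquad K(Y)=\rho(Y)\,\frac{Z^{-s(Y)}(\Int Y)}{Z^{s(Y)}(\Int Y)},
\end{equation}
provided that the denominators do not vanish for the contours in $W$.

The number of contours of size $n$ through a point is at most $C^n$. By the theorem of Koteck\'y and Preiss \cite{KP86}, there is therefore $\tau=\tau(d)$ with the following property. If $|K(Y)|\leq\E^{-\tau|Y|}$ for all $Y$, then
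\begin{equation}\label{eq:KP}
\Xi^s(W,K)=\exp\sum_{X:\ \mathrm{dist}(X,W^c)\geq2}\varkappa^s(X),\qquad\quad \sup_x\sum_{X\ni x}|\varkappa^s(X)|\,\E^{|X|}\leq\frac{3^{-d}}{10}.
\end{equation}
Here $X$ runs over finite connected sets, and $\varkappa^s(X)$ is an absolutely convergent power series, with real coefficients, in the $K(Y)$ such that $\overline Y\subset X$. For translation invariant $K$, set
$$\pp^s(K)=\sum_{X\ni0}\frac{\varkappa^s(X)}{|X|},\qquad \Delta^s(W,K)=\log\Xi^s(W,K)-\pp^s(K)\,|W|.$$
Only the sets $X$ within distance $1$ of $\overline Y$ contribute to $\Delta^s(\Int Y,K)$. Hence
\begin{equation}\label{eq:bounds}
|\pp^s(K)|\leq\frac1{10},\qquad|\Delta^s(\Int Y,K)|\leq\frac{|Y|}{10}.
\end{equation}

We now let the weights depend on a parameter $t$, in a disc centred on the real axis, and on $a$, in the region $|\Re a|<1$, $|\Im a|<\ell$, where $\ell\in[3,\infty]$. We assume the following:
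\begin{enumerate}[(A)]
\item The weights are holomorphic in $(t,a)$, and $|\rho(Y)|\leq\E^{-(\tau+4)|Y|}$.
\item If $t$ is real and $a$ is imaginary, then $\rho(-Y)$ is the complex conjugate of $\rho(Y)$.
\item The weights are translation invariant.
\end{enumerate}

\begin{lemma}\label{lem:axis}
Assume (A) and (B), with $t$ real and $a$ imaginary. Then no $Z^s(W)$ vanishes, and $|K(Y)|=|\rho(Y)|$ in \eqref{eq:polymer}. This remains true if the sum in the exponent of \eqref{eq:Z} is restricted to $W\cap\Lambda$, for a fixed set $\Lambda$, and $|W|$ is replaced by $|W\cap\Lambda|$ in \eqref{eq:polymer}.
\end{lemma}

\begin{proof}
By (B), $Z^-(W)$ and $Z^+(W)$ are complex conjugates. We argue by induction on $|W|$. For a contour in $W$, the ratio in \eqref{eq:polymer} is well defined and has modulus one. So \eqref{eq:KP} applies in $W$, and $Z^s(W)\neq0$.
\end{proof}

\subsection{A fixed point equation}
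Assume (A)--(C). For $t$ real and $a=\I\xi$, let $K$ be given by \eqref{eq:polymer}, and put
$$\varphi_t(\xi)=\xi+\Im\pp^+(K).$$
This function is continuous, and $|\varphi_t(\xi)-\xi|\leq 1/10$. We construct its inverse for complex $t$ by a variant of the equations of Pirogov and Sinai \cite{PS75}, in which the difference of the two free energies is prescribed and is purely imaginary.

\begin{proposition}\label{prop:fixed}
There is a function $\xi(t,\varphi)$, defined for complex $t$ in the disc and real $|\varphi|<\ell-1$, holomorphic in $t$ and $\mathcal C^\infty$ in $\varphi$, such that:
\begin{enumerate}[(i)]
\item $|\xi-\varphi|\leq1/10$ and $|\partial_\varphi\xi-1|\leq1/4$;
\item at $a=\I\xi(t,\varphi)$, the weights \eqref{eq:polymer} are well defined, $|K(Y)|\leq\E^{-\tau|Y|}$, and
\begin{equation}\label{eq:phase}
2\I\varphi=2a+\pp^+(K)-\pp^-(K);
\end{equation}
\item for $t$ real and $|\varphi|\leq\ell-2$, $\xi(t,\varphi)$ is real and $\varphi_t(\xi(t,\varphi))=\varphi$.
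\end{enumerate}
\end{proposition}

\begin{proof}
Consider the Banach space of pairs $(K,\alpha)$, with $K$ translation invariant and $\alpha\in\CC$, normed by $\max(\sup_Y|K(Y)|\,\E^{\tau|Y|},|\alpha|)$. On its open unit ball define $T(K,\alpha)=(K',\alpha')$ by
\begin{align*}
K'(Y)&=\rho(Y;t,\I\varphi+\alpha)\,\exp\big(-2\I s\varphi\,|\Int Y|+\Delta^{-s}(\Int Y,K)-\Delta^{s}(\Int Y,K)\big),\\
\alpha'&=\tfrac12\big(\pp^-(K)-\pp^+(K)\big),
\end{align*}
where $s=s(Y)$. Since $\varphi$ is real, the volume term has modulus one. By (A) and \eqref{eq:bounds}, $|K'(Y)|\leq\E^{-(\tau+3)|Y|}$ and $\|T\|\leq1/10$.

The map $T$ is bounded and its coordinates are holomorphic, so it is holomorphic in $(K,\alpha,t)$. By Cauchy's inequality, its differential in $(K,\alpha)$ has norm at most $1/5$ on the ball of radius $1/2$. It therefore has a unique fixed point, of norm at most $1/10$. This point is a uniform limit of iterates, so it is holomorphic in $t$.

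On the ball of radius $1/2$, taking $j$ derivatives in $\varphi$ multiplies the bound on $K'(Y)$ by at most $C_j|Y|^{2j}$, which is absorbed by the factor $\E^{-3|Y|}$. So $T$ is $\mathcal C^\infty$, and
$$\|\partial_\varphi T\|\leq\sup_{n\geq1}\,(2+2n^2)\,\E^{-3n}\leq 1/5.$$
By the implicit function theorem, the fixed point is $\mathcal C^\infty$ in $\varphi$, with a derivative of norm at most $1/4$. We define $\xi$ by $\I\xi=\I\varphi+\alpha$, and (i) follows.

The equation $\alpha'=\alpha$ is \eqref{eq:phase}. Given this, the equation $K'=K$ reads
$$K(Y)=\rho(Y)\,\frac{\E^{-sa|\Int Y|}\,\Xi^{-s}(\Int Y,K)}{\E^{sa|\Int Y|}\,\Xi^{s}(\Int Y,K)}.$$
By induction on $|\fil(\overline Y)|$, the function $K$ is the one in \eqref{eq:polymer}. This proves (ii).

Finally, let $t$ be real and $|\varphi|\leq\ell-2$. By continuity, there is a real $\xi_0$ with $\varphi_t(\xi_0)=\varphi$. Let $K$ be given by Lemma \ref{lem:axis} at $a=\I\xi_0$. The numbers $\pp^\pm(K)$ are conjugate, so \eqref{eq:phase} holds. Hence $(K,\I\xi_0-\I\varphi)$ is a fixed point of $T$ in the unit ball, and $\xi(t,\varphi)=\xi_0$ by uniqueness.
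\end{proof}

\subsection{Application to the Ising model}
The next lemma identifies $\varphi_t$ with the counting function of the zeros.

\begin{lemma}\label{lem:identify}
Let $F_n(h)$ be $\E^{v_nh}$ times a polynomial in $\E^{-2h}$ of degree at most $v_n$, with non-negative coefficients and without zeros in the open unit disc. Suppose that $v_n^{-1}\log F_n(h)$ converges for $h>0$ to $f(\beta,h)$ plus a constant. Suppose also that, on an open interval $I\ni0$, $F_n(\I\theta)\neq0$ and $v_n^{-1}\arg F_n(\I\theta)$ converges uniformly to a function $N$, the argument being continuous and zero at $0$. Then $N=N_\beta$ on $I$.
\end{lemma}

\begin{proof}
Up to a real constant, $v_n^{-1}\log F_n(h)-h$ equals $v_n^{-1}\sum_j\log(1-z/z_j)$, with $z=\E^{-2h}$ and $|z_j|\geq1$. By Vitali's theorem, the convergence extends to $\Re h>0$. The imaginary parts are harmonic and bounded by $\pi/2$. They are continuous up to $\I I$ and converge uniformly there. By the Poisson formula, $\Im f(\beta,\cdot)$ extends continuously to $\I I$, with boundary value $N$. On the other hand, by \eqref{eq:LY},
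$$\partial_\theta\Im f(\beta,\eps+\I\theta)=\int_{[0,\pi)}\Re\coth(\eps+\I\theta-\I\theta')\,\nu_\beta(d\theta'),$$
and this Poisson integral converges weakly to $\pi\nu_\beta$ as $\eps\to0$.
\end{proof}

\begin{proposition}\label{prop:low}
There are $u_0>0$ and a function $\Theta(u,y)$ on $\{|u|<u_0\}\times\R$, holomorphic in $u$ and $\mathcal C^\infty$ in $y$, with $\Theta(0,y)=y$ and $|\partial_y\Theta-1|\leq1/4$, which is the quantile function when $u>0$.
\end{proposition}

\begin{proof}
Call $x$ incorrect if the spins within distance $1$ of $x$ are not all equal. The components of the set of incorrect points, labelled by the spins on their shells, are the usual contours. Take $t=u$, $a=h$, $\ell=\infty$ and
$$\rho(Y)=\sum_\sigma u^{n(\sigma)}\,\E^{h\sum_{x\in\overline Y}(\sigma_x-s(Y))}.$$
The sum runs over the configurations whose only contour is $Y$, and $n(\sigma)$ is the number of edges with unequal spins. Since $n(\sigma)\geq3^{-d}|Y|$, conditions (A)--(C) hold for $|u|$ small. If $\Lambda$ is a box and $\Lambda'$ is the set of its points at distance at least $3$ from $\Lambda^c$, then
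\begin{equation}\label{eq:gas}
Z^\pm(\Lambda)=\E^{\pm h|\Lambda|}\sum_{A\subset\Lambda'}u^{|\partial_eA|}\,\E^{\mp2h|A|},
\end{equation}
where $\partial_eA$ is the edge boundary of $A$.

For $u>0$, $Z^+(\Lambda)$ is a normalised Ising partition function with plus boundary condition, so the Lee--Yang theorem applies to it. By Lemma \ref{lem:axis} and \eqref{eq:KP}, its argument at $h=\I\theta$ is $\varphi_u(\theta)|\Lambda|+O(|\partial\Lambda|)$. Lemma \ref{lem:identify} gives $N_\beta=\varphi_u$, and we take $\Theta=\xi$. At $u=0$ all the weights vanish, so $\Theta(0,y)=y$.
\end{proof}

The following counterpart is proved in Section \ref{sec:coarse}. We write $m^*$ for the spontaneous magnetization at the given value of $\beta$.

\begin{proposition}\label{prop:all}
Let $\beta>\beta_c$. There are a disc $D$ centred at $\E^{-2\beta}$, a number $y_0>0$ and a function $\Theta$ on $D\times[-y_0,y_0]$, holomorphic in $u$ and $\mathcal C^\infty$ in $y$, with $|m^*\partial_y\Theta-1|\leq1/4$, which is the quantile function when $u$ is real.
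\end{proposition}

\section{Residues of deconvolution and propagation of analyticity}\label{sec:gauss}

\subsection{Size of the residues in the complex plane}
Let $g$ be a smooth complex function on a compact interval $J$, with $|g|\leq M$. We define $\psi_\lambda$ by \eqref{eq:residue}, the integral being over $J$. Clearly,
\begin{equation}\label{eq:apriori}
|\psi_\lambda(\zeta)|\leq M\,\E^{\lambda(\Im\zeta)^2/2}.
\end{equation}
Analyticity removes the exponential factor. Conversely, the inversion formula below will turn any gain in the exponent into analyticity.

\begin{lemma}\label{lem:gauss}
\begin{enumerate}[(i)]
\item Suppose that $[y_*-r,y_*+r]\subset J$, and that $g$ extends holomorphically to a neighbourhood of the disc $|\zeta-y_*|\leq r$, with $|g|\leq M$ on this disc. Then $|\psi_\lambda(\zeta)|\leq3M$ for all $\lambda>0$ and $|\zeta-y_*|\leq r/4$.
\item For every $\kappa>0$ and every $x$ in the interior of $J$,
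\begin{equation}\label{eq:inversion}
g(x)=\lim_{R\to\infty}\sum_\pm\int_0^R\E^{-\lambda\kappa^2/2}\Big(\kappa\,\psi_\lambda(x\mp\I\kappa)\mp\frac{\I}{\lambda}\,\psi_\lambda'(x\mp\I\kappa)\Big)\frac{d\lambda}{\sqrt{8\pi\lambda}}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), replace the segment $[y_*-r,y_*+r]$ in \eqref{eq:residue} by the broken line through $\zeta$ with the same endpoints. On the whole new path $|\Im(\zeta-y)|\leq\frac13|\Re(\zeta-y)|$, so $\Re(\zeta-y)^2\geq\frac45|\zeta-y|^2$. The broken line and the real part of the path each contribute at most $\sqrt{5/4}\,M$.

For (ii), put $w=x-y$. Completing the square shows that the integrand of \eqref{eq:inversion} equals
\begin{equation}\label{eq:integrand}
\frac1{2\pi}\int_J\Big(\kappa\pm\frac{\I w}2\Big)\,\E^{\lambda(\pm\I\kappa w-w^2/2)}\,g(y)\,dy.
\end{equation}
We have $\pm\I\kappa w-w^2/2=\pm\I w(\kappa\pm\I w/2)$. Integrating in $\lambda$ and adding the two terms therefore gives
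$$\int_J\frac{\sin(\kappa Rw)}{\pi w}\,\E^{-Rw^2/2}\,g(y)\,dy.$$
Since $g$ is Lipschitz, replacing $g(y)$ by $g(x)$, and then $J$ by $\R$, costs $O(R^{-1/2})$. The integral of the kernel over $\R$ is the standard Gaussian measure of $[-\kappa\sqrt R,\kappa\sqrt R]$, which tends to $1$.
\end{proof}

\subsection{Interpolation in the temperature}
Let $U$ be a connected finite union of open discs centred on the real axis, with $0\in U$.

\begin{proposition}\label{prop:propagate}
Let $g(u,y)$ be bounded on $U\times J$, holomorphic in $u$ and smooth in $y$. Let $\mathcal E$ be the set of $u\in U\cap(0,\infty)$ such that $g(u,\cdot)$ is analytic at some interior point of $J$. Then at least one of the following holds:
\begin{enumerate}[(i)]
\item $\mathcal E$ is a countable union of compact sets of zero capacity;
\item $g$ extends holomorphically to a neighbourhood in $\CC^2$ of $(0,y_*)$, for some interior point $y_*$ of $J$.
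\end{enumerate}
\end{proposition}

\begin{proof}
Fix rational numbers $y_*$ and $r>0$ with $[y_*-2r,y_*+2r]\subset J$, an integer $M\geq\sup|g|$, and a compact interval of $U\cap(0,\infty)$ with rational endpoints. Let $E$ be the set of $u$ in this interval such that $g(u,\cdot)$ extends holomorphically to $|\zeta-y_*|<2r$, with modulus at most $M$. By Montel's theorem, $E$ is compact. The set $\mathcal E$ is the union of these countably many sets. Suppose that one of them has positive capacity.

Let $\psi_\lambda(u,\zeta)$ be the residues of $g(u,\cdot)$; they are holomorphic on $U\times\CC$. For $|\zeta-y_*|\leq r/4$, they satisfy \eqref{eq:apriori} for all $u\in U$, and they are bounded by $3M$ for $u\in E$. Since $E$ has positive capacity, its harmonic measure in the domain $U\setminus E$ is positive. It is therefore at least some $\gamma\in(0,1)$ on a small disc $U_0$ around $0$. The two-constant theorem \cite[\S4.3]{Ran95} gives
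$$|\psi_\lambda(u,\zeta)|\leq3M\,\E^{(1-\gamma)\lambda(\Im\zeta)^2/2}\qquad(u\in U_0,\ |\zeta-y_*|\leq r/4,\ \lambda>0).$$

Take $\kappa=r/8$, and $0<\eps<r/16$ so small that $(1-\gamma)(\kappa+2\eps)^2<\kappa^2$. Let $u\in U_0$, and let $x$ be complex with $|x-y_*|<\eps$. By the last bound and Cauchy's inequality, the integrand of \eqref{eq:inversion} is $O(\E^{-c\lambda})$ for $\lambda\geq1$, uniformly in $(u,x)$. For $\lambda\leq1$ it is bounded, by \eqref{eq:integrand}. So the right-hand side of \eqref{eq:inversion} is holomorphic in $(u,x)$, and it equals $g$ for real $x$.
\end{proof}

\section{Cubic droplets and the natural boundary}\label{sec:proof}

\subsection{The low-temperature polynomials}
Decompose the set $A$ in \eqref{eq:gas} into nearest-neighbour components. The Mayer expansion \cite[Chapter 5]{FV17} shows that the coefficient of $u^k$ in
$|\Lambda|^{-1}\log\sum_{A\subset\Lambda'}u^{|\partial_eA|}z^{|A|}$
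is a polynomial in $z$ of bounded degree, which converges as $\Lambda\uparrow\Z^d$ to
$$P_k(z)=\sum_{m\geq1}\frac1{m!}\sum_{(A_1,\ldots,A_m)}\mathcal U(A_1,\ldots,A_m)\,z^{|A_1|+\cdots+|A_m|}.$$
The inner sum runs over tuples of finite nearest-neighbour connected sets with $\sum|\partial_eA_i|=k$, up to a common translation. The Ursell coefficient $\mathcal U$ equals $1$ if $m=1$, has modulus at most $m^{m-2}$, and vanishes unless $\bigcup A_i$ is connected.

\begin{lemma}\label{lem:poly}
One has $|P_k(z)|\leq\E^{Ck\log (k+1)}$ for $|z|\leq1$. If $k=2dL^{d-1}$ with $L\geq1$ an integer, then $P_k$ has degree $L^d$, and its leading coefficient is at least $1$.
\end{lemma}

\begin{proof}
A contributing tuple has a union of diameter at most $k$, and each $A_i$ is determined by its boundary edges. There are thus at most $2^k(Ck^d)^k$ tuples, and $m^{m-2}/m!\leq\E^k$. This gives the bound. By the isoperimetric inequality,
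$$\sum_i|A_i|\leq\sum_i\Big(\frac{|\partial_eA_i|}{2d}\Big)^{\frac d{d-1}}\leq\Big(\frac k{2d}\Big)^{\frac d{d-1}}=L^d,$$
and the second inequality is strict if $m\geq2$. So the coefficient of $z^{L^d}$ counts single sets, and the cube of side $L$ is one of them.
\end{proof}

\begin{proposition}\label{prop:zero}
There is no $y_*\in\R$ such that the function $\Theta$ of Proposition \ref{prop:low} extends holomorphically to a neighbourhood of $(0,y_*)$.
\end{proposition}

\begin{proof}
Fix a real $y$, and put $h=\I\Theta(u,y)$. By Proposition \ref{prop:fixed}(ii) and \eqref{eq:KP},
$$\frac1{|\Lambda|}\log\big(\E^{\mp h|\Lambda|}Z^\pm(\Lambda)\big)\longrightarrow\pp^\pm(K)$$
uniformly in $|u|<u_0$. So the Taylor coefficients in $u$ converge. Inserting this in \eqref{eq:phase} gives an identity of formal power series in $u$:
\begin{equation}\label{eq:formal}
y=\Theta(u,y)+\sum_{k\geq1}u^k\,S_k(\Theta(u,y)),\qquad S_k(\theta)=\frac{P_k(\E^{-2\I\theta})-P_k(\E^{2\I\theta})}{2\I}.
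\end{equation}

Suppose that $\Theta$ is holomorphic near $(0,y_*)$. As $\Theta(0,y)=y$, it has a holomorphic inverse in the second variable, of the form $\theta+\sum_{k\geq1} u^k\widetilde S_k(\theta)$. Then \eqref{eq:formal} also holds with $\widetilde S_k$ in place of $S_k$. By induction on $k$, $\widetilde S_k=S_k$ at the real points near $y_*$, and hence on a complex disc. Cauchy's inequality gives $\eps>0$ and $C$ such that
$$|S_k(\theta)|\leq C^k\qquad(k\geq1,\ |\theta-y_*|<\eps).$$

Take $k=2dL^{d-1}$ and $n=L^d$, so that $k\log k=o(n)$ as $L\to\infty$. Consider the polynomial
$$R(z)=z^n\big(P_k(z)-P_k(1/z)\big).$$
By Lemma \ref{lem:poly}, $|R(0)|\geq1$, and $|R|\leq\E^{o(n)}$ on the unit circle, hence in the unit disc. Fix $\varrho<1$ close to $1$. An arc of the circle $|z|=\varrho$, of relative length $\gamma>0$ independent of $L$, consists of points $\E^{-2\I\theta}$ with $|\theta-y_*|<\eps$. On this arc $|R|\leq2\varrho^nC^k$. Since $\log|R|$ is subharmonic,
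$$0\leq\log|R(0)|\leq\gamma\,n\log\varrho+o(n),$$
which is false for large $L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
For (i), take $U=\{|u|<u_0\}$, $J=[-\pi,\pi]$, and $\beta_0>\beta_c$ with $\E^{-2\beta_0}<u_0$. The image of the interior of $J$ by the quantile function contains a period of $\nu_\beta$.

For (ii), cover $[0,\E^{-2\beta_1}]$ by the disc of Proposition \ref{prop:low} and finitely many discs given by Proposition \ref{prop:all}, chosen in the right half-plane. Let $U$ be their union, and $J=[-y_0,y_0]$ with the smallest of the values $y_0$. When two discs overlap, their functions $\Theta(\cdot,y)$ agree on a real interval, and hence on the overlap. So $\Theta$ is well defined on $U\times J$. We take $\theta_0=y_0/2$.

In both cases $g=\partial_y\Theta$ is bounded. It is holomorphic in $u$, as a limit of bounded difference quotients. For $u>0$ we have $g\geq3/4$. Therefore $\nu_\beta$ has, on the stated interval, the positive smooth density
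$$\theta\longmapsto\frac{1}{\pi\,g(u,N_\beta(\theta))}.$$

If $g$ extended holomorphically near some $(0,y_*)$, then so would $\Theta$, by integration in $y$. This contradicts Proposition \ref{prop:zero}. By Proposition \ref{prop:propagate}, $\mathcal E$ is a countable union of compact sets of zero capacity. Let $\mathcal N$ be the set of $\beta>\beta_c$ such that $\E^{-2\beta}$ belongs to the set $\mathcal E$ of case (i), or to that of case (ii) for one of the values $\beta_1=\beta_c+1/j$, $j\geq1$. It suffices to treat these values of $\beta_1$. Smooth changes of variable preserve zero capacity, so $\mathcal N$ has the required form.

Finally, suppose that $f(\beta,\cdot)$ extends holomorphically near a point $\I\theta$ of the stated interval, or that the density is analytic at $\theta$. In both cases $N_\beta$, which is the boundary value of $\Im f$, is analytic near $\theta$. Its derivative is positive, so its inverse is analytic near $N_\beta(\theta)$. Hence $\E^{-2\beta}\in\mathcal E$ and $\beta\in\mathcal N$. \qed

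\section{Quantiles of the Lee--Yang zeros: the coarse-graining method}\label{sec:coarse}

In this appendix we prove Proposition \ref{prop:all}. We write the random-cluster measure as a function of independent variables by means of the Glauber dynamics, as in Harel and Spinka \cite{HS22}. Such codings were used for cluster expansions by Ott \cite{Ott20} and by D'Alimonte and Gassmann \cite{DG26}. Here we also keep track of the sign of the locally dominant cluster, and we obtain an exact contour model with two phases.

Fix $\beta>\beta_c$ and $p=1-\E^{-2\beta}$. Let $\FK$ be the random-cluster measure on $\Z^d$ with parameters $p$ and $q=2$, and let $\FK^1_r$, $\FK^0_r$ be the wired and free measures in $[-r,r]^d$. Give each vertex an independent fair sign, its \emph{coin}. Give the spin $+1$ to the infinite cluster, and to each finite cluster the coin of its first vertex in the lexicographic order. The spins then follow the plus state $\langle\cdot\rangle^+_\beta$, and $m^*=\FK[0\leftrightarrow\infty]$; see \cite{Gri06}.

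Let $b$ be a large even integer. Put $Q_x=bx+[0,b)^d$ and $Q_A=\bigcup_{x\in A}Q_x$, and let $Q_x^i$ be the union of the cubes $Q_y$ with $y$ within distance $i$ of $x$. An edge is \emph{attached} to the cube of its first endpoint. A path or a cluster is \emph{long} if its diameter is at least $b/2$, and short otherwise. We call $x$ \emph{regular} if each of the $3^d$ cubes of $Q^1_x$ contains a long open path, and all the long open paths in $Q^1_x$ are connected inside $Q_x^1$. We use two known facts.
\begin{enumerate}[(F1)]
\item For an edge $e$ at the origin, $\FK^1_r[e\text{ open}]-\FK^0_r[e\text{ open}]\leq C\E^{-cr}$.
\item $\FK[x\text{ is not regular}]\leq C\E^{-cb}$.
\end{enumerate}
For $d\geq3$, (F1) follows from the mixing theorem of Duminil-Copin, Goswami and Raoufi \cite[Corollary 1.4]{DGR20}, and (F2) from Pisztora \cite[Theorem 3.1]{Pis96} together with Bodineau \cite{Bod05}. For $d=2$, both are standard consequences of duality and of exponential decay at high temperature \cite{ABF87}.

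\subsection{Regular shells}
For a finite connected set $A$, let $E(A)$ be the set of edges that lie in some $Q^1_y$ with $y\in A\cup\partial A$.

\begin{lemma}\label{lem:static}
Suppose that all the points of $\partial A$ are regular.
\begin{enumerate}[(i)]
\item If two vertices of $Q_{A\cup\partial A}$ are connected, they are connected in $E(A)$.
\item A long cluster that meets $Q_A$, but no cube of the outer shell of $A$, is finite and has its first vertex in $Q_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y,y'$ are adjacent and regular, a long path of $Q_{y'}$ lies in both $Q^1_y$ and $Q^1_{y'}$. Each shell is connected. Hence all the long paths of the boxes $Q^1_y$, for $y$ in a given shell, are connected to each other in $E(A)$.

An excursion of an open path outside $Q_{A\cup\partial A}$ starts and ends in cubes $Q_y,Q_{y'}$ of the same shell. If it is short, it stays in $Q^1_y$. If it is long, it begins with a long path in $Q^1_y$ and ends with one in $Q^1_{y'}$, so it can be replaced by a path in $E(A)$. This proves (i).

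The cluster in (ii) lies in $Q_{\fil(A)}$, so it is finite. Suppose that it meets $Q_H$ for a hole $H$. It then meets a cube of the shell in $H$. Being long, it contains the long paths of that shell. Choose $y\in H$ with the smallest first coordinate. This point is in the shell, so the cluster meets $Q_{y-(1,0,\ldots,0)}$. Its first vertex is therefore not in $Q_H$.
\end{proof}

\subsection{Space-time cells}
Give each edge a Poisson clock of rate one, and each ring a uniform variable in $[0,1]$. At a ring of $e$, the edge becomes open if this variable is below a threshold, and closed otherwise. The threshold is $p$ if the endpoints of $e$ are connected without $e$, and $p/(2-p)$ if they are not.

The \emph{upper chain} of a box, started at a given time, begins with all the edges of $\Z^d$ open and updates only those of the box. The \emph{lower chain} begins with all edges closed. When the box grows or the starting time recedes, upper chains decrease and lower chains increase. The limit of the upper chains has law $\FK$ at each fixed time, and it lies between all lower and upper chains. Let $\omega$ be its value at time $0$.

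A \emph{cell} is a point $(x,j)\in\Z^d\times\N$. Its \emph{marks} are the rings and uniform variables of the edges attached to $Q_x$ during $I_j=[-(j+1)b,-jb]$, together with the coins of $Q_x$ if $j=0$. Consider the two chains of $Q^2_x$ started at time $-(j+2)b$. The cell is \emph{good} if, at all times of $I_j$, they agree on $Q^1_x$, and $x$ is regular for them and remains so when any one edge is closed. Otherwise the cell is \emph{bad}. This depends only on the marks within distance $2$ of the cell.

\begin{lemma}\label{lem:good}
The probability that a cell is bad tends to $0$ as $b\to\infty$.
\end{lemma}

\begin{proof}
We follow the argument of Martinelli and Olivieri \cite{MO94}. Let $\delta(n)$ be the largest probability, over the edges $e$ at the origin, that the two chains of $[-n,n]^d$ differ at $e$ after a time $n$. It is non-increasing, and it tends to $0$ by (F1) and the convergence of finite chains. For $1\leq r\leq n$, we claim that
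$$\delta(2n)\leq Cr^d\,\delta(n)^2+C\E^{-cr}.$$
Indeed, after a time $n$, the chains of $[-2n,2n]^d$ differ somewhere in $[-r,r]^d$ with probability at most $Cr^d\delta(n)$. Given this event, they differ at $e$ at the end with probability at most $\delta(n)$. On the complementary event, both coincide in $[-r,r]^d$ with a configuration of law $\FK$. They then lie between the free and wired dynamics of $[-r,r]^d$ started from this configuration. In law, the first of these stays above $\FK^0_r$ and the second below $\FK^1_r$, so (F1) gives the claim.

Suppose that $\delta(n)\leq\E^{-s}$, with $s$ large and $s\leq cn/4$. Taking $r=\lceil2s/c\rceil$ gives $\delta(2n)\leq\E^{-3s/2}$. By iteration, $\delta(n)\leq C\E^{-\sqrt n}$.

By this bound, (F2) and finite energy, the condition defining a good cell fails at a fixed time with probability at most $C\E^{-c\sqrt b}$. After a first failure, no clock of $Q^1_x$ rings during a time $b^{-d}$ with probability at least $c$, and the failure then persists. Integrating over time, the cell is bad with probability at most $Cb^{d+1}\E^{-c\sqrt b}$.
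\end{proof}

\begin{lemma}\label{lem:determine}
Let $S$ be a finite connected set of cells, and $A$ a component of $\{x:(x,0)\in S\}$. On the event that all the cells of $\partial S$ are good, the restriction of $\omega$ to $E(A)$ is a function of the marks within distance $3$ of $S$.
\end{lemma}

\begin{proof}
Consider the upper chain of any sufficiently large box, started sufficiently early. For $(x,j)\in\partial S$, its values on $Q^1_x$ during $I_j$ are those of the two chains of this cell. For $(x,j)\in S$, we compute its values on the edges attached to $Q_x$ during $I_j$, treating all the rings in chronological order. The initial values are known, because $(x,j+1)\in S\cup\partial S$.

At a ring of an edge $e$ attached to $Q_x$, let $A'$ be the component of $x$ in $\{y:(y,j)\in S\}$. The current configuration is known on $E(A')$, and the points of $\partial A'$ are regular when $e$ is closed. By Lemma \ref{lem:static}(i), we know whether the endpoints of $e$ are connected without $e$, and hence the result of the update. This computation does not depend on the large box or on the starting time, so it also gives $\omega$.
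\end{proof}

\subsection{The contour representation}
Let $|t|<b^{-d-1}$, $|\Re a|<1$ and $|\Im a|<3$. Put $h=a/(m^*b^d)$ and
$$H_x=h\sum_{v\in Q_x}\sigma_v+t\sum_{vw\text{ attached to }Q_x}\sigma_v\sigma_w,\qquad F_\Lambda=\Big\langle\exp\sum_{x\in\Lambda}H_x\Big\rangle^+_\beta,$$
where $\Lambda$ is a box. The variables $H_x$ are bounded independently of $b$.

Variables that depend on the marks within distance $2$ of distinct cells can be split into $m=5^{d+1}$ families of independent variables. For such variables $G_i$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\esper\prod_i|G_i|\leq\prod_i\|G_i\|_{m}.
\end{equation}
Let us say that $x\in\Z^d$ is good or bad if the cell $(x,0)$ is. For $b$ large, \eqref{eq:holder}, Lemma \ref{lem:good} and the Peierls argument show that almost surely all components of bad cells are finite, and each point lies in $\fil(A)$ for only finitely many components $A$ of bad points.

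\subsubsection{The phase labels}
For a good point $x$, let $\eta(x)$ be the spin of the long paths in $Q^1_x$. Adjacent good points have the same label. The variable $H_x$ is a function of $\eta(x)$ and of the marks within distance $2$ of $(x,0)$, since each vertex involved is either connected to these long paths or in a short cluster.

Let $A$ be a component of bad points, and $S$ the component of bad cells containing $A\times\{0\}$. A long cluster that meets $Q_A$ either reaches the outer shell and carries its label, or takes its spin from a coin in $Q_A$, by Lemma \ref{lem:static}(ii). The long paths of each inner shell belong to such a cluster. By Lemmas \ref{lem:static}(i) and \ref{lem:determine}, the labels of the inner shells and the variables $H_x$, $x\in A$, are functions of the outer label and of the marks within distance $3$ of $S$. We call this the \emph{rule} of $A$. Reversing the outer label and all the coins reverses all the labels and spins given by the rule.

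Two good points that are separated by no component $A$ are joined by a path of good points: any path between them can be diverted along shells. In particular, the infinitely many points that lie in no $\fil(A)$ are joined to each other, so their label is $+1$. It follows that $\eta(x)$ is obtained from $+1$ by applying the rules of the components that surround $x$, starting with the outermost one.

\subsubsection{The expansion}
Let $V\supset\Lambda$ be a large box. Keep only the components of bad cells that meet $V\times\{0\}$, and define labels by the previous procedure, using only their rules. These labels form the unique function that obeys these rules, takes equal values at adjacent points, and equals $+1$ near infinity. Let $F_{\Lambda,V}$ be the expectation of $\exp\sum_{x\in\Lambda}H_x$ computed with them. Almost surely the sum is unchanged for $V$ large. So $F_{\Lambda,V}\to F_\Lambda$ as $V\uparrow\Z^d$, uniformly in $(t,a)$.

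For a given value of $\eta(x)$, put
$$G_x=1_{\{x\text{ good}\}}\,\exp\big(1_\Lambda(x)\,(H_x-a\eta(x))\big)-1.$$
Then
\begin{equation}\label{eq:expansion}
F_{\Lambda,V}=\sum_{B,\eta}\esper\bigg[\chi(B,\eta)\prod_{x\in B_0\cap\Lambda}\E^{H_x}\prod_{x\in V\setminus B_0}(1+G_x)\bigg]\prod_{x\in\Lambda\setminus B_0}\E^{a\eta(x)}.
\end{equation}
Here $B$ runs over the finite sets of cells all of whose components meet $V\times\{0\}$, and $B_0=\{x:(x,0)\in B\}$. The function $\eta:\Z^d\setminus B_0\to\{\pm1\}$ takes equal values at adjacent points and is $+1$ near infinity. The factor $\chi(B,\eta)$ indicates that the cells of $B$ are bad, that those of $\partial B$ are good, and that $\eta$ obeys the rules of the components of $B_0$.

As $b\to\infty$, the proportion of vertices of $Q_x$ in long clusters tends to $m^*$ in probability, by the ergodic theorem. The sum of the other spins of $Q_x$ is centred given $\omega$, and has variance $o(b^{2d})$. So $H_x-a\eta(x)\to0$ in probability on the event that $x$ is good. This holds for both values of $\eta(x)$, uniformly in $(t,a)$. By Lemma \ref{lem:good}, the $\mathrm L^m$ norms of $G_x$ and of the indicator of a bad cell are at most some $\eps_b$, with $\eps_b\to0$.

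Expand the product of the $1+G_x$ as a sum over the subsets $\mathcal D\subset V\setminus B_0$. Consider the points of $\Z^d$ within distance $3$ of $\mathcal D$ or of the projection of $B$. The components of this set, labelled by the values of $\eta$ on their shells, form a matching family of contours. Factors that belong to different contours depend on marks in disjoint columns, so the expectation factorises. Each factor depends only on the restriction of $(B,\mathcal D,\eta)$ to its contour. Conversely, for a matching family, any choice of such restrictions can be glued into a triple $(B,\mathcal D,\eta)$.

Define $\rho_{\Lambda,V}(Y)$ by summing, over the restrictions that produce $Y$, the corresponding expectation multiplied by
$$\E^{-s(Y)a|\overline Y\cap\Lambda|}\prod_{x\in(\overline Y\cap\Lambda)\setminus B_0}\E^{a\eta(x)}.$$
Then \eqref{eq:expansion} is the partition function \eqref{eq:Z} with $s=+$, with these weights and with the exponent restricted to $\Lambda$, in the limit $W\uparrow\Z^d$. Only contours that meet $V$ have a non-zero weight.

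A restriction with $|B|+|\mathcal D|=n$ has $|Y|\leq7^dn$. For a given $Y$, there are at most $C^{|Y|+n}$ such restrictions, because $B\cup(\overline Y\times\{0\})$ is connected. By \eqref{eq:holder},
$$|\rho_{\Lambda,V}(Y)|\leq C^{|Y|}\sum_{n\geq7^{-d}|Y|}(C\eps_b)^n,$$
with $C$ independent of $b$. We now fix $b$ so large that the right-hand side is at most $\E^{-(\tau+4)|Y|}$, and that $b^{-d-1}<\beta$. All the sums above then converge absolutely, and (A) holds. Reversing the coins and the labels changes $a$ into $-a$, and the weights are real when $t$ and $a$ are real. This gives (B).

The weights $\rho$ defined in the same way with $\Lambda=V=\Z^d$ satisfy (A)--(C), with $\ell=3$. Moreover,
\begin{equation}\label{eq:local}
\rho_{\Lambda,V}(Y)=\rho(Y)\ \text{ if }\overline Y\subset\Lambda,\qquad\rho_{\Lambda,V}(Y)=\rho_{\emptyset,V}(Y)\in\R\ \text{ if }\overline Y\cap\Lambda=\emptyset.
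\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:all}]
Let $t$ be real and $a=\I\xi$. By Lemma \ref{lem:axis} and \eqref{eq:KP}, and because $F_{\emptyset,V}=1$,
$$\log F_{\Lambda,V}=a|\Lambda|+\sum_X\big(\varkappa^+_{\Lambda,V}(X)-\varkappa^+_{\emptyset,V}(X)\big).$$
The terms $\varkappa^+_{\emptyset,V}(X)$ are real. By \eqref{eq:local}, the summand vanishes if $\fil(X)\cap\Lambda=\emptyset$. If $X\subset\Lambda$, then $\varkappa^+_{\Lambda,V}(X)$ is the term of the translation invariant model. For the remaining sets, $\fil(X)$ meets $\partial\Lambda$.

A set $X$ with $x\in\fil(X)$ meets a given coordinate half-line from $x$ within distance $|X|$. So, by \eqref{eq:KP}, the sum of $|\varkappa^+(X)|$ over these sets is bounded by a constant. Consequently, uniformly in $V$ and $\xi$,
$$|\log F_{\Lambda,V}|\leq C|\Lambda|,\qquad\Im\log F_{\Lambda,V}=\varphi_t(\xi)\,|\Lambda|+O(|\partial\Lambda|).$$
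These logarithms are continuous in $\xi$ and real at $\xi=0$. Letting $V\uparrow\Z^d$, we see that $F_\Lambda\neq0$, and that its continuous argument satisfies the same estimate.

As a function of $h$, $F_\Lambda$ has the form required in Lemma \ref{lem:identify}, with $v=b^d|\Lambda|$. The couplings $\beta$ and $\beta+t$ are positive, so $F_\Lambda$ has no zero in $\Re h>0$, by the theorems of Lee--Yang and Hurwitz. Conditioning on the spins outside $Q_\Lambda$ shows that $v^{-1}\log F_\Lambda\to f(\beta+t,h)-f(\beta,0)$ for real $h$. Lemma \ref{lem:identify} gives
$$N_{\beta+t}(\theta)=b^{-d}\,\varphi_t(m^*b^d\theta)\qquad(m^*b^d|\theta|<3).$$
By Proposition \ref{prop:fixed}, the function
$$\Theta\big(\E^{-2(\beta+t)},y\big)=\frac{\xi(t,b^dy)}{m^*b^d},\qquad|y|\leq b^{-d},$$
has all the required properties on a small disc around $\E^{-2\beta}$.
\end{proof}

\end{document}
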